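\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,array}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Li}{Li}

\title{Linear forms in logarithmic numbers at a common scale\\[4pt]
\large Powers, quotients, and a polylogarithmic exceptional set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The irrationality exponent of $\log a$ is two for positive rational
$a\ne1$. The optimal exponent is not known for $\log^2a$, for
$\log a/\log b$, or for the logarithm of a general algebraic number.
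We prove the optimal inequality in all three families, one scale at a
time, outside a very small set of arguments. Let $R$ be any nonconstant
real rational function. Given $H$, for every sufficiently large $Q$, all
but $O((\log H)^C)$ of the positive rationals $a$ of height at most $H$
satisfy $|P(R(\log a))|>Q^{-n-\eps}$ for every nonzero integer polynomial
$P$ of degree at most $n$ and height at most $Q$. The exponent $n$ is
best possible. The same theorem covers linear forms in polynomials in
polylogarithms, and in $G$-functions with a large differential Galois
group. The arguments need not be small or close to one another.
The exceptional set may vary with $Q$, so no new individual irrationality
exponent is determined.
\end{abstract}

\paragraph{Contribution and source attribution.}
The starting point is Chudnovsky's paper \cite{C1}, which builds on
OpenAI's proof of $\mu(\pi)=2$ \cite{OAI}. From these papers come the
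separated weights, the truncation of local solutions, and the outline of
the curve inequality. One multiplicity lemma of \cite{C1} is quoted.
The passage to hyperplanes in an exterior power is Schmidt's \cite{S},
with a lemma of Evertse \cite{E}. Auxiliary variables that satisfy a
differential system go back to graded Pad\'e approximation
\cite{C84,FR}. What is added here is a zero estimate at many centers
for such systems, and its use with a different approximation at each
center.

\section{Results and organization}

Write $H(u/v)=\max(|u|,v)$ for a reduced fraction. There are about $H^2$
positive rationals of height at most $H$. In the table, $R$ is a
nonconstant rational function with real coefficients. For each large $Q$,
every inequality holds for all but $O((\log H)^C)$ arguments $a$ of height
at most $H$. It holds simultaneously for all integer coefficients of
modulus at most $Q$, not all zero.

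\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{@{}>{\raggedright\arraybackslash}p{0.38\textwidth}
>{\raggedright\arraybackslash}p{0.35\textwidth}
>{\raggedright\arraybackslash}p{0.19\textwidth}@{}}
\toprule
\textbf{Target}&\textbf{Conclusion}&\textbf{Statement}\\
\midrule
$\xi=\log^ka$, $\log a/\log b$, or $\log(\alpha a)$, with $k,b,\alpha$ fixed
&$|q\xi-p|>Q^{-1-\eps}$&Corollary~\ref{cor:log}\\
$\xi=R(\log a)$ and $\deg P\le n$
&$|P(\xi)|>Q^{-n-\eps}$&Corollary~\ref{cor:log}\\
Linearly independent real polynomials $f_0,\dots,f_n$ in
$\log,\Li_1,\dots,\Li_s$, with $0<a<1$
&$|\sum X_jf_j(a)|>Q^{-n-\eps}$&Corollary~\ref{cor:poly}\\
\bottomrule
\end{tabular}
\end{center}

All of these follow from Theorem~\ref{thm:main}.
Section~\ref{sec:conv} describes the admissible functions, and
Section~\ref{sec:state} gives the statements. The proof occupies
Sections~\ref{sec:zero}--\ref{sec:end}. Section~\ref{sec:open} explains
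where the result falls short of the conjectures for a fixed number.

\section{Introduction and relation to earlier work}

\subsection{Fixed logarithms}
Following \cite{OAI}, Liu, Jiang and Zhang \cite{LJZ} proved
$\mu(\log a)=2$ for positive rational $a\ne1$. Chudnovsky \cite{C1}
obtained $\mu(\log\alpha)\le2d$ in degree $d$, and
$\mu(\log a/\log b)\le3$ for multiplicatively independent positive
rationals. He later lowered $2d$ to $d+1$, and more precisely to two plus
the rank of the group of conjugate ratios \cite{C3}. He also proved the
optimal bound for linear forms in $1$ and logarithms of rationals
\cite{C2}; see \cite{CC} for algebraic arguments.

These proofs use one approximation at all the centers of interpolation,
multiplying it by integers. They therefore concern linear expressions.
For polynomials of degree $n$ in $\log a$, the classical measures have an
exponent that is roughly quadratic in $n$ and depends on $a$; see
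\cite{FN}. The expected exponent is $n$.

\subsection{Small arguments}
The methods of Galochkin, Bombieri and the Chudnovskys
\cite{Ga,B,CC85} treat nonlinear expressions in $G$-functions at points
sufficiently close to the origin. In this spirit \cite{C1} proves
$\mu(\log^k(1+1/b))\le2+\eps$ for large integers $b$. Such statements hold
at every large scale for a fixed argument, which is stronger than our
conclusion. On the other hand they require a small argument and algebraic
Taylor coefficients at the origin. We need neither.

\subsection{Qualitative independence and counting}
Baldi, Binyamini and Urbanik \cite{BBU} show that exact relations of
bounded degree between periods are rare in families. A proof of Schanuel's
conjecture was announced this month; see \cite[Remark~1]{La}. These
statements concern exact relations, and they are not used below.
The size of our exceptional set recalls Wilkie's conjecture \cite{BNZ}.
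There both the argument and the value have height at most $H$. Here the
approximations are arbitrarily large compared with $H$, and the count
does not depend on their size.

\section{Conventions and admissible systems}\label{sec:conv}

Consider a system
\begin{equation}\label{eq:system}
 U'=A(x)U+B(x),\qquad A\in M_k(\Q(x)),\quad B\in\Q(x)^k .
\end{equation}
Fix a nonconstant $T\in\Z[x]$ such that $TA$ and $TB$ are polynomial.
Let $b$ bound the degrees of $T$, $TA$ and $TB$. Fix an open real interval
$I$ without zeros of $T$, and a point $x_0\in I$. For $a\in I\cap\Q$, let
$U_a(t)\in\Q[[t]]^k$ be the expansion, in $t=x-a$, of the solution that
vanishes at $a$. The system is \emph{admissible} if there is $\kappa>0$
such that the following hold for every $a\in I\cap\Q$.
\begin{itemize}
\item[(A)] For each $s\ge1$, the coefficients of $t,\dots,t^s$ in $U_a$
have a common denominator at most $(2H(a))^{\kappa s}$.
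\item[(B)] The components of $U_a$ are algebraically independent over
$\C(t)$.
\end{itemize}
Let $c(x,U)\in\C^k$ be the value at $x_0$ of the solution that takes the
value $U$ at $x$. It is an invertible affine function of $U$, and it is
constant along solutions. An \emph{admissible function of degree at most
$g$} is a real-valued function on $I$ of the form
\[
 f(x)=R\bigl(c(x,0)\bigr),\qquad R\in\C[c_1,\dots,c_k],\quad\deg R\le g.
\]
No arithmetic condition is placed on the coefficients of $R$.

\paragraph{Logarithms.}
Take $U'=1/x$, $I=(0,\infty)$ and $x_0=1$. Then $U_a=\log(1+t/a)$ and
$c(x,0)=-\log x$. Condition (A) follows from
$\operatorname{lcm}(1,\dots,s)\le3^s$, and (B) is clear. Every real
polynomial in $\log x$ is admissible.

\paragraph{Polylogarithms.}
On $I=(0,1)$ take $U_0'=1/x$, $U_1'=1/(1-x)$ and $U_j'=U_{j-1}/x$ for
$2\le j\le s$. The solution vanishing at $a$ is
\[
 U_0=\log(x/a),\qquad
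 U_j=\Li_j(x)-\sum_{0\le i<j}\Li_{j-i}(a)\frac{\log^i(x/a)}{i!}.
\]
Each integration costs one least common multiple, which gives (A).
Condition (B) is the classical algebraic independence of
$\log,\Li_1,\dots,\Li_s$ over $\C(x)$. Putting $x=x_0$ gives triangular
formulas for $c(a,0)$. Hence every real polynomial in these functions is
admissible.

\paragraph{Other $G$-functions.}
Let $Y'=\mathcal MY$ be the companion system of the minimal equation of a
$G$-function in $\Q[[x]]$, of order $k\ge2$. Suppose that its differential
Galois group contains $\mathrm{SL}_k$ or $\mathrm{Sp}_k$, as happens for
${}_2F_1(\frac12,\frac12;1;x)$. Put $U=V-(1,0,\dots,0)$, where
$V'=-\mathcal M^{\mathsf T}V$. Condition (A) follows from Galochkin's
condition, which holds by \cite{CC85} and passes to the dual system
\cite{An}. Condition (B) holds because the Galois orbit of a nonzero
solution has dimension $k$. Since $V^{\mathsf T}Y$ is constant, every real
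polynomial in real solutions of the equation is admissible.

\section{Linear forms: statements and proof strategy}\label{sec:state}

Given $f_0,\dots,f_n$, call $a$ \emph{$(Q,\eps)$-exceptional} if some
nonzero $X\in\Z^{n+1}$ satisfies
\[
 \max_j|X_j|\le Q,\qquad
 |X_0f_0(a)+\dots+X_nf_n(a)|\le Q^{-n-\eps}.
\]

\begin{theorem}\label{thm:main}
Fix an admissible system, integers $n,g\ge1$, and $0<\eps\le1$. There is a
constant $C$, depending only on these data, with the following property.

Let $f_0,\dots,f_n$ be admissible functions of degree at most $g$. Let
$\mathcal P\subset I\cap\Q$ be a set of points of height at most $H$,
where $H\ge3$. Suppose that no nontrivial real linear combination of the
$f_j$ vanishes at more than $Z$ points of $\mathcal P$, where $Z\ge1$.
Then, for every sufficiently large $Q$, at most
\[
 Z\,(2\log H)^C
\]
points of $\mathcal P$ are $(Q,\eps)$-exceptional.
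\end{theorem}

The threshold for $Q$ depends on all the data and is ineffective. By
Dirichlet's theorem the exponent $n$ cannot be lowered at any point.
Some power of $\log H$ is necessary: for $f_0=1$ and $f_1=\log x/\log2$,
every power of two is exceptional for all large $Q$.

\begin{corollary}\label{cor:log}
Let $R\in\R(z)$ have degree $g\ge1$, and let $n\ge1$, $\eps>0$, $H\ge3$.
For every sufficiently large $Q$, all but $(2\log H)^{C(n,g,\eps)}$
positive rationals $a$ of height at most $H$ satisfy
\[
 \bigl|P\bigl(R(\log a)\bigr)\bigr|>Q^{-n-\eps}
\]
for every nonzero $P\in\Z[X]$ of degree at most $n$ and height at most $Q$.
\end{corollary}
\begin{proof}
Write $R=R_1/R_2$ in lowest terms and put
$f_j=(R_1^jR_2^{n-j})(\log x)$. We may take $Z=ng$. Discard the at most
$g$ poles and apply the theorem with a smaller $\eps$, which absorbs the
factors $R_2(\log a)^n$.
\end{proof}

The choices $R=z^k$, $R=z/\log b$ and $R=z+\log\alpha$ give the three
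families mentioned in the abstract. In the last one, $C$ does not depend
on the degree of $\alpha$. The count is small enough to be meaningful on
very sparse sets. For example, a subgroup of $\Q_{>0}$ of finite rank
$\rho$ has order $(\log H)^\rho$ elements of height at most $H$. When
$\rho>C$, the proportion of exceptions among them tends to zero.

\begin{corollary}\label{cor:poly}
Let $f_0,\dots,f_n$ be linearly independent admissible functions, and let
$I'\subset I$ be a compact interval. For $H\ge3$ and all sufficiently
large $Q$, the number of $(Q,\eps)$-exceptional rationals in $I'$ of height
at most $H$ is $O((\log H)^C)$, with an implied constant independent of
$H$ and $Q$. For polynomials in $\log,\Li_1,\dots,\Li_s$ one may take
$I'=(0,1)$.
\end{corollary}
\begin{proof}
In a finite-dimensional space of real-analytic functions, the number of
zeros of a nonzero element on a compact interval is bounded. The
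polylogarithms belong to a Pfaffian chain on $(0,1)$, so in that case
Khovanskii's theorem \cite{Kh} gives a bound on the whole interval.
\end{proof}

The next statement combines all scales. Let $\mathcal N(\xi,Q)$ count the
reduced fractions with $q\le Q$ and $0<|\xi-p/q|<q^{-2-\eps}$. The gap
principle gives $O(\log\log Q)$ for each $\xi$, and hence $O(H^2)$ for the
left side below.

\begin{corollary}\label{cor:count}
For $R\in\R(z)$ of degree $g\ge1$ and $H\ge3$, with poles omitted from the
sum,
\[
 \limsup_{Q\to\infty}\frac1{\log\log Q}
 \sum_{a>0,\ H(a)\le H}\mathcal N\bigl(R(\log a),Q\bigr)
 \le(2\log H)^{C(g,\eps)}.
\]
\end{corollary}
\begin{proof}
Put $\chi=(1+\eps)/(1+\eps/2)$. A counted fraction satisfies
$\max(|p|,q)\le Q'$ and $|q\xi-p|\le Q'^{-1-\eps/2}$ whenever
$(|\xi|+1)q\le Q'\le q^\chi$. In the variable $\log\log Q'$, the length of
this interval tends to $\log\chi$ as $q\to\infty$. For fixed $\xi$ and
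large $Q'$ the intervals are disjoint, since two fractions sharing $Q'$
would have an integer determinant of modulus at most $2Q'^{-\eps/2}$.
Now integrate Corollary~\ref{cor:log}, with $n=1$ and $\eps/2$, over
$Q'\le Q^\chi$.
\end{proof}

To prove the theorem we suppose that $K$ points are exceptional at $m$
widely separated scales. The box principle gives one integer polynomial
that is small along an analytic family containing all the targets. The
relative number of conditions is exponentially small in $m$. The degree
in $x$ can therefore be so low that the heights of the points do not
matter, as soon as $m$ is a large multiple of $\log\log H$. The
approximations then force high vanishing at each point. A zero estimate
allows only $e^{O(m)}$ such points, and this is a power of $\log H$.

\section{A weighted zero estimate at many centers}\label{sec:zero}

Work in affine space of dimension $M=1+m(k+1)$, with coordinates $x$ and
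$m$ blocks $(U_i,z_i)\in\C^k\times\C$. Give $x$ the weight $w_0$, and each
coordinate of block $i$ the weight $w_i$. The weights are positive
integers. Put $\Omega=\{T(x)\ne0\}$.

At $P\in\Omega$ use the local coordinates
\begin{equation}\label{eq:local}
 t=x-x(P),\qquad u_i=U_i-U_{i,P}(t),\qquad y_i=z_i-z_i(P),
\end{equation}
where $U_{i,P}$ is the solution of \eqref{eq:system} with value $U_i(P)$
at $t=0$. Give them the weights $w_0,w_i,w_i$. Let $\ord_PF$ be the least
weight of a monomial in the expansion of $F$.

\begin{theorem}\label{thm:zero}
Assume \textup{(B)}, and let $0<\theta<1$ be rational. There is
$C_*=C_*(M,b,\theta)\ge1$ such that the following holds whenever
\begin{equation}\label{eq:sep}
 w_i>C_*w_{i-1}^M\qquad(1\le i\le m).
\end{equation}
Let $P_j=(a_j,(0,z_{ji})_i)$ for $1\le j\le K$, where the
$a_j\in I\cap\Q$ are distinct and, for each $i$, the complex numbers
$z_{1i},\dots,z_{Ki}$ are distinct. If $D>0$ and a nonzero polynomial $F$
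of weighted degree at most $D$ satisfies $\ord_{P_j}F\ge3\theta D$ for all
$j$, then $K\theta^M\le1$.
\end{theorem}

This is a statement of the type of Dyson's lemma; compare \cite{EV,Na}.
The proof follows the plan of \cite[Section~5]{C1}. The residue argument
used there is replaced by a splitting of the tangent space, which permits
several coordinates of equal weight.

\subsection{Derivatives and transverse multiplicity}

Put $D_0=\partial_x+\sum_i(AU_i+B)\cdot\partial_{U_i}$. Give the operator
$TD_0$ the cost $w_0$, and each partial derivative in block $i$ the cost
$w_i$. A \emph{word} is a composition of these operators, and its cost is
the sum of their costs. A word of cost $s$ maps polynomials to polynomials
and raises the weighted degree by at most $bs$.

Let $\Phi(t)$ be the fundamental matrix of $U'=AU$ at $x(P)$, with
$\Phi(0)$ the identity. Replacing $u_i$ by $\Phi(t)^{-1}u_i$ in
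\eqref{eq:local} does not change $\ord_P$. We call the resulting
coordinates \emph{flat}. In them $D_0=\partial_t$. On terms of lowest
weight, our operators act as nonzero constant multiples of the flat
partial derivatives. Consequently a word of cost $s$ lowers $\ord_P$ by at
most $s$, and
\begin{equation}\label{eq:words}
 \ord_PF>s\iff
 \text{every word of cost at most $s$, applied to $F$, vanishes at $P$.}
\end{equation}

A \emph{normal basis} of a subvariety is a set of vector fields that gives
a basis of its normal space at general points. We quote the following
result.

\begin{lemma}[{\cite[Lemma~5.4]{C1}}]\label{lem:mult}
Let polynomials of weighted degree at most $D'$ have an irreducible
common-zero component $\mathcal Z$ of codimension $l\ge1$. On an open set
meeting $\mathcal Z$, take a commuting analytic frame with positive costs.
Suppose that all frame derivatives of these polynomials of cost less than
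$\eps'D'$ vanish on $\mathcal Z$. Then, for every normal basis
$\mathcal A$ of coordinate fields and every normal basis $\mathcal B$ of
frame fields,
\[
 \prod_{\mathcal A}\textup{weight}\le
 2\,l!\,\eps'^{-l}\prod_{\mathcal B}\textup{cost}.
\]
\end{lemma}

Set $\sigma=\theta/(b+1)$ and $C_*=2\,M!\,(2M/\sigma)^M$.

\subsection{The curve inequality}

Let $\Gamma$ be an irreducible affine curve. For a point $\mathfrak p$ of
its smooth complete model, write $v_{\mathfrak p}$ for the valuation. Put
\[
 \deg_w\Gamma=\sum_{\mathfrak p}\max\Bigl(0,
 \max_\phi\frac{-v_{\mathfrak p}(\phi)}{\text{weight}(\phi)}\Bigr),
\]
where $\phi$ runs over the affine coordinates. If $\mathfrak p$ lies over
a center $P_j$, let $h_{\mathfrak p}$ be the minimum of
$v_{\mathfrak p}(\phi)/\text{weight}(\phi)$ over the local coordinates
\eqref{eq:local}. Sums of $h_{\mathfrak p}$ extend over all such
$\mathfrak p$.

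\begin{proposition}\label{prop:curve}
Under the hypotheses of Theorem~\ref{thm:zero}, including the existence
of $F$, every $\Gamma$ satisfies
$\deg_w\Gamma\ge\theta\sum h_{\mathfrak p}$.
\end{proposition}
\begin{proof}
Suppose that $\Gamma$ violates the inequality.

\emph{A persistent component.}
Apply to $F$ a word of cost at most $\sigma D$. The result has degree at
most $2D$ and order at least $2\theta D$ at each center. If it were nonzero
on $\Gamma$, it would have at least $2\theta D\sum h_{\mathfrak p}$ zeros
and at most $2D\deg_w\Gamma$ poles. Hence it vanishes on $\Gamma$. By
\eqref{eq:words}, the algebraic subsets
\[
 V_s=\{P\in\Omega:\ord_PF>s\sigma D/M\},\qquad0\le s\le M,
\]
of $\Omega$ all contain $\Gamma\cap\Omega$. Choose nested irreducible
components of $V_M\subset\dots\subset V_0$ containing this curve. Their
dimensions lie between $1$ and $M-1$, so some $\mathcal Z$ is a component
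of both $V_s$ and $V_{s+1}$. The equations of $V_s$ supplied by
\eqref{eq:words} have order greater than $\sigma D/M$ at every point of
$\mathcal Z$. Apply Lemma~\ref{lem:mult} to the flat frame at a general
point $P$ of $\mathcal Z$. It gives
\begin{equation}\label{eq:bases}
 \prod_{\mathcal A}\text{weight}\le C_*\prod_{\mathcal B}\text{cost}.
\end{equation}
At $P$ the flat frame consists of $D_0$ and the coordinate fields of the
blocks.

\emph{Splitting the tangent space.}
Suppose that $x$ is nonconstant on $\mathcal Z$. Let $\mathcal T$ be the
tangent space at $P$, and let $E_i$ be the span of the coordinate fields of
block $i$. Not every $E_i$ lies in $\mathcal T$, since otherwise
$\mathcal T=\ker dx$. Let $i$ be the largest index with
$E_i\not\subset\mathcal T$. Let $E_<$ be spanned by $D_0$ and the lower
blocks, and let $E_>\subset\mathcal T$ be spanned by the higher blocks.

Let $l\ge1$ be the dimension of the image of $E_i$ in the normal space.
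Some coordinate normal basis contains $l$ fields of block $i$, so its
product of weights is at least $w_i^l$. A frame normal basis with fewer
than $l$ fields of block $i$ would have product of costs at most
$w_i^{l-1}w_{i-1}^M$. This is excluded by \eqref{eq:sep} and
\eqref{eq:bases}. Now form a frame normal basis by first spanning the image
of $E_<$ and then adding fields of block $i$. At least $l$ must be added.
The images of $E_<$ and $E_i$ therefore meet only in zero, and
\[
 \mathcal T=(\mathcal T\cap E_<)\oplus(\mathcal T\cap E_i)\oplus E_>.
\]

Project to the coordinates $(x,U_i,z_i)$. Since $dx$ is nonzero on
$\mathcal T$, the image of $\mathcal T$ is
$\C D_0\oplus(\mathcal T\cap E_i)$, which has codimension $l$. Thus the
closure $\mathcal Y$ of the projection of $\mathcal Z$ is a proper
irreducible subvariety, and its ideal is stable under $TD_0$. It contains
the projection $(a_j,0,z_{ji})$ of a center on $\Gamma$. It therefore
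contains the whole solution curve $(a_j+t,U_{a_j}(t),z_{ji})$. By (B) this
curve is Zariski dense in the hyperplane $z_i=z_{ji}$. Hence $\mathcal Y$
is that hyperplane.

\emph{A single center.}
We have shown that $x$ or some $z_i$ is constant on $\Gamma$. So $\Gamma$
meets only one center $P_j$. If $x$ is nonconstant on $\Gamma$, put
$\phi=x-a_j$. Otherwise $t=0$ on $\Gamma$, and the other local coordinates
restrict to $U_i$ and $z_i-z_{ji}$; let $\phi$ be a nonconstant one.
Comparing the zeros and poles of $\phi$ gives
$\sum h_{\mathfrak p}\le\deg_w\Gamma$. This is a contradiction.
\end{proof}

\subsection{From curves to the number of centers}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
Let $W$ be a common multiple of the weights. Embed affine space by all
monomials of weight at most $W$. The projective closure has degree
$W^M/\Pi$, where $\Pi=w_0\prod_iw_i^{k+1}$.

At each center, truncate the solution in the definition of $u_i$ after
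degree $\lfloor w_i/w_0\rfloor$. The omitted terms have weight greater than
$w_i$, so the numbers $h_{\mathfrak p}$ are unchanged. The local
coordinates are now algebraic regular parameters. Take the ideal generated
by their powers $\phi^{W/\text{weight}(\phi)}$. It has multiplicity
$W^M/\Pi$, and valuation $Wh_{\mathfrak p}$ on a branch.

Blow up these $K$ ideals. Let $\mathcal E$ be the exceptional Cartier
divisor and $\mathcal L$ the pullback of the hyperplane class. On the
strict transform of an affine curve, $\mathcal L-\theta\mathcal E$ has
degree $W(\deg_w\Gamma-\theta\sum h_{\mathfrak p})\ge0$. A curve at
infinity misses $\mathcal E$, and $-\mathcal E$ is positive on contracted
curves. Hence $\mathcal L-\theta\mathcal E$ is nef. Kleiman's theorem
\cite[Theorem~1.4.9]{Lz} gives
\[
 0\le(\mathcal L-\theta\mathcal E)^M=(1-K\theta^M)\,W^M/\Pi .\qedhere
\]
\end{proof}

\section{From a small linear form to a rational hyperplane}\label{sec:geo}

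Put $r=n+1$ and write $f_j(x)=R_j(c(x,0))$. On $\C^r$ consider the forms
\[
 L_0(c;X)=\sum_{j=0}^nR_j(c)X_j,\qquad L_j(c;X)=X_j\quad(1\le j\le n).
\]
Let $1\le q\le n$ and $N=\binom rq$. For a subset $J$ of $\{0,\dots,n\}$
with $q$ elements, let $L_J(c;\cdot)$ be the exterior product of the $L_j$
with $j\in J$. It is a linear form on $\bigwedge^q\C^r=\C^N$. We write
$L_{J,a}$ for its specialization at $c=c(a,0)$, which is real.

\begin{lemma}[Evertse \cite{E}]\label{lem:ev}
Let $\psi_1,\dots,\psi_N$ be independent linear forms on a real space with
basis $v_1,\dots,v_N$. Suppose $|\psi_l(v_i)|\le\mu_i$ for all $l,i$, where
$\mu_1\le\dots\le\mu_N$. One can renumber the forms, and add to each $v_i$
an integer combination of its predecessors, so that
$|\psi_l(v_i)|\ll_N\min(\mu_l,\mu_i)$.
\end{lemma}
\begin{proof}
Renumber so that $\psi_N=\sum_{l<N}\alpha_l\psi_l$, with $|\alpha_l|\le1$,
on the span of $v_1,\dots,v_{N-1}$. Induction on this span gives the bounds
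for $i<N$. Choose a real combination of the new $v_1,\dots,v_{N-1}$ on
which $\psi_1,\dots,\psi_{N-1}$ take the same values as on $v_N$. Round its
coefficients and subtract it from $v_N$. Then $|\psi_l(v_N)|\ll\mu_l$ for
$l<N$. The value of $\psi_N-\sum\alpha_l\psi_l$ at $v_N$ is unchanged, so
$|\psi_N(v_N)|\ll\mu_N$.
\end{proof}

\begin{lemma}\label{lem:hyper}
Fix $a$ with $f_0(a)\ne0$. Suppose that $a$ is $(Q,\eps)$-exceptional with
$Q$ large, and put $w=\lceil\log Q\rceil$. There are $q\in\{1,\dots,n\}$
and a rational subspace $S\subset\R^r$ of dimension $r-q$ with the
following properties.
\begin{itemize}
\item[(i)] The restriction of $L_{0,a}$ to $S$ has norm $O(1/Q)$.
\item[(ii)] The hyperplane
$\mathcal H=\{v\in\bigwedge^q\R^r:v\wedge\bigwedge^{r-q}S=0\}$ has a basis
of integer vectors $v_1,\dots,v_{N-1}$ such that
\[
 |L_{J,a}(v_i)|\le e^{b_Jw},\qquad |b_J|\le4r^2,\qquad
 \sum_Jb_J\le-\eps/r^2,
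\]
for some real numbers $b_J$.
\end{itemize}
\end{lemma}
\begin{proof}
Implied constants are independent of $Q$. Put $\gamma_0=-n(1+\eps/r)$ and
$\gamma_j=1+\eps/r$ for $j\ge1$, and write
$\gamma_J=\sum_{j\in J}\gamma_j$. Let $\lambda_1\le\dots\le\lambda_r$ be
the successive minima of $\Z^r$ for the norm
$\max_jQ^{-\gamma_j}|L_{j,a}|$, attained at independent vectors
$\mathbf x_1,\dots,\mathbf x_r$. The hypothesis and Minkowski's theorem
give
\[
 Q^{-2}\ll\lambda_1\le Q^{-\eps/r},\qquad
 1\ll\lambda_r\ll Q^{2n},\qquad\lambda_1\cdots\lambda_r\asymp1.
\]
Choose $p\le n$ with $\lambda_p/\lambda_{p+1}\ll Q^{-\eps/(rn)}$. Put
$q=r-p$, and let $S$ be spanned by $\mathbf x_1,\dots,\mathbf x_p$.

Let $\mathbf s=\mathbf x_1\wedge\dots\wedge\mathbf x_p$. If $|J|=p$ and
$0\in J$, then
$|L_{J,a}(\mathbf s)|\ll Q^{\gamma_J}\lambda_1\cdots\lambda_p\ll Q^{-1}$.
These numbers are coordinates of the contraction of $\mathbf s$ by
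$L_{0,a}$, which lies in $\bigwedge^{p-1}\ker L_{0,a}$. The Euclidean norm
of the contraction is $\|\mathbf s\|$ times the norm of $L_{0,a}|_S$.
Since $\|\mathbf s\|\ge1$, this proves (i).

Order the $N$ exterior products of $q$ of the $\mathbf x_i$ by the
corresponding products $\mu_1\le\dots\le\mu_N$ of minima. The last is
$\mathbf x_{p+1}\wedge\dots\wedge\mathbf x_r$, and the others span
$\mathcal H$. Also $\prod\mu_l\asymp1$ and
$\mu_{N-1}/\mu_N=\lambda_p/\lambda_{p+1}$. Apply Lemma~\ref{lem:ev} to the
forms $Q^{-\gamma_J}L_{J,a}/q!$. For a suitable ordering
$J_1,\dots,J_N$ and all $i<N$, it gives
\[
 |L_{J_l,a}(v_i)|\ll Q^{\gamma_{J_l}}\min(\mu_l,\mu_{N-1}).
\]
Each right side lies between constant multiples of $Q^{-2nr}$ and
$Q^{2nr}$. Their product is $O(Q^{-\eps/(rn)})$. This proves (ii) for large
$Q$.
\end{proof}

Note that $\mathcal H$ determines $S$.

\section{The auxiliary polynomial and its vanishing}\label{sec:aux}

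\subsection{Fixed data}

Put $\Lambda=5r^2$. Choose a positive rational $\eta\le\eps/(100r^44^r)$,
and put
\[
 G=\lceil kg/\eta^2\rceil,\qquad\theta=\frac{\eta}{3(G+2)}.
\]
Given $\ell\ge1$, put $w_0=\lceil G\ell/\eta\rceil$. Let $m$ be the least
integer with
\begin{equation}\label{eq:m}
 m\ge1/\eta,\qquad48\Lambda^22^rm^2w_0\le e^{\eta^2m}.
\end{equation}
Then $m=O(1+\log\ell)$, with a constant depending only on $k,g,n,\eps$.

Call a finite set $\mathcal P_0\subset I\cap\Q$ an \emph{$\ell$-cluster} if
there are $x_1\in I$ and $\varrho\ge4e^{-\ell}$ with these properties:
\begin{itemize}
\item the closed disc $\mathbb D=\{|x-x_1|\le\varrho\}$ contains no zero of
$T$, and $|x|\le e^\ell$ on it;
\item each $a\in\mathcal P_0$ has $|a-x_1|\le\varrho/4$ and
$H(a)\le e^\ell$;
\item for $a\in\mathcal P_0$ and $s\ge1$, the coefficients of
$t,\dots,t^s$ in $U_a$ have a common denominator at most $e^{\ell s}$.
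\end{itemize}

\begin{proposition}\label{prop:cluster}
Let $\mathcal P_0$ be an $\ell$-cluster on which $f_0$ does not vanish, and
fix $q$. For $a\in\mathcal P_0$ fix real numbers $b_J(a)$ with
\[
 |b_J(a)|\le\Lambda,\qquad\sum_Jb_J(a)\le-\eps/(2r^2).
\]
Suppose that, for infinitely many positive integers $w$, there are pairwise
distinct hyperplanes $\mathcal H(a,w)\subset\R^N$, $a\in\mathcal P_0$, each
spanned by integer vectors $v$ with $|L_{J,a}(v)|\le e^{b_J(a)w}$ for all
$J$. Then $|\mathcal P_0|\le\theta^{-M}$.
\end{proposition}

The rest of this section proves the proposition. Choose $w_1,\dots,w_m$
among the given integers $w$, with $w_1$ very large and with
\eqref{eq:sep}. Let $\tau$ be a large common multiple of $w_0,\dots,w_m$,
and put $d_i=\tau/w_i$ for $0\le i\le m$.

We shall meet finitely many factors of the form
$c_0^{\,d_1+\dots+d_m}\tau^{c_0}$, where $c_0$ may depend on all the fixed
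data but not on $w_1,\dots,w_m,\tau$. We call them \emph{negligible}. Since
$d_1+\dots+d_m\le m\tau/w_1$, each is at most $e^\tau$ once $w_1$ and then
$\tau$ are large. The coefficients of the $R_j$ enter the estimates only
through these factors and through the lower bound for $w_1$.

\subsection{Construction}

Let $\mathcal V$ be the space of polynomials
$F(x,U_1,X_1,\dots,U_m,X_m)$, with $U_i\in\C^k$ and $X_i\in\C^N$, that have
degree at most $d_0$ in $x$, have total degree at most $Gd_i$ in $U_i$, and
are homogeneous of degree $d_i$ in $X_i$.

On $\mathbb D$, express $U_i$ as an affine function of $c_i=c(x,U_i)$ with
holomorphic coefficients. For the variables $X_i$, note that $L_J=X_J$ if
$0\notin J$. If $0\in J$, then $L_J-R_0X_J$ is a sum of terms
$\pm R_jX_{J'}$ with $0\notin J'$. So each $R_0(c)X_J$ is a combination of
the forms $L_{J'}$ with coefficients of degree at most $g$ in $c$. This
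gives an expansion
\begin{equation}\label{eq:expand}
 F\prod_iR_0(c_i)^{d_i}
 =\sum_{\gamma,\delta}F_{\gamma,\delta}(x)
 \prod_ic_i^{\gamma_i}\prod_{i,J}L_J(c_i;X_i)^{\delta_{iJ}},
\end{equation}
where $|\gamma_i|\le(G+g)d_i$ and $\sum_J\delta_{iJ}=d_i$. Each
$F_{\gamma,\delta}$ is holomorphic on $\mathbb D$ and linear in $F$. If
$\|F\|$ is the largest modulus of a coefficient, then
\begin{equation}\label{eq:sup}
 \sup_{\mathbb D}|F_{\gamma,\delta}|\le e^{2\tau}\|F\|,
\end{equation}
because $e^{\ell d_0}\le e^\tau$ and the remaining factor is negligible.

Call $\delta$ \emph{balanced} if
$|\sum_i\delta_{iJ}/d_i-m/N|\le\eta m$ for every $J$.

\begin{lemma}\label{lem:aux}
There is a nonzero $F\in\mathcal V$ with integer coefficients and
$\|F\|\le e^\tau$ such that $|F_{\gamma,\delta}(x)|\le5e^{-2\Lambda m\tau}$
whenever $\delta$ is unbalanced and $|x-x_1|\le\varrho/2$.
\end{lemma}
\begin{proof}
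We make Taylor coefficients small by the box principle, as in
Waldschmidt's construction \cite{W}. For $\delta$ uniformly distributed and
$J$ fixed, the numbers $\delta_{iJ}/d_i\in[0,1]$ are independent with mean
$1/N$. By Hoeffding's inequality the unbalanced proportion is at most
$2Ne^{-2\eta^2m}$. Moreover
\[
 \binom{(G+g)d_i+k}{k}\Big/\binom{Gd_i+k}{k}\le(1+g/G)^k\le e^{\eta^2}.
\]
Hence there are at most $2Ne^{-\eta^2m}\dim\mathcal V/d_0$ pairs
$(\gamma,\delta)$ with $\delta$ unbalanced.

For each such pair take the real and imaginary parts of the first
$4\Lambda m\tau$ Taylor coefficients of $F_{\gamma,\delta}$ in
$(x-x_1)/\varrho$. By \eqref{eq:m}, the number of real linear forms in $F$
so obtained is at most
\[
 16\Lambda Nmw_0e^{-\eta^2m}\dim\mathcal V\le\frac{\dim\mathcal V}{3\Lambda m}.
\]
There are more than $e^{\tau\dim\mathcal V}$ polynomials with integer
coefficients in $[0,e^\tau]$. On them each form has modulus at most
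$e^{3\tau}$, by \eqref{eq:sup}. Its range is covered by at most
$e^{3\Lambda m\tau}$ intervals of length $e^{-2\Lambda m\tau}$. So two of
the polynomials fall in the same interval for every form. Let $F$ be their
difference. On the half disc, the first $4\Lambda m\tau$ terms of
$F_{\gamma,\delta}$ contribute at most $2\sqrt2\,e^{-2\Lambda m\tau}$. The
remaining terms contribute at most
$2^{1-4\Lambda m\tau}e^{3\tau}\le2e^{-2\Lambda m\tau}$.
\end{proof}

\subsection{The analytic upper bound}

Fix $a\in\mathcal P_0$ and write $b_J=b_J(a)$. Let
$v_{i1},\dots,v_{i,N-1}$ be a basis of $\mathcal H(a,w_i)$ consisting of
integer vectors as in the proposition. Let $v_{iN}$ be a standard basis
vector outside this hyperplane. Substitute
\begin{equation}\label{eq:subst}
 x=a+t,\qquad U_i=U_a(t)+u_i,\qquad
 X_i=\sum_{j<N}s_{ij}v_{ij}+y_iv_{iN}
\end{equation}
in $F$. Give $t$ the weight $w_0$, the variables $u_i,y_i$ the weight
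$w_i$, and the $s_{ij}$ the weight zero. Consider the polydisc
\[
 |t|\le\varrho/4,\qquad|s_{ij}|\le1,\qquad
 \|u_i\|_\infty,\ |y_i|\le e^{-2\Lambda w_i}.
\]
Since $c$ is constant along solutions, we have
$c_i=c(a,0)+O(e^{-2\Lambda w_i})$ on the whole polydisc. This is the
purpose of the variables $U_i$: the argument $x$ moves through a disc of
fixed size, while the linear forms stay almost fixed. As
$\|v_{ij}\|\ll e^{\Lambda w_i}$ and $b_J\ge-\Lambda$, it follows that
\[
 |L_J(c_i;X_i)|\ll e^{b_Jw_i},\qquad|R_0(c_i)|\gg1.
\]

The choice of $\eta$ gives $\eps/(2r^2N)\ge10N\Lambda\eta$. For balanced
$\delta$ we therefore have
\[
 \sum_{i,J}b_Jw_i\delta_{iJ}
 \le m\tau\Bigl(-\frac{\eps}{2r^2N}+N\Lambda\eta\Bigr)
 \le-9\Lambda\eta m\tau,
\]
while $|F_{\gamma,\delta}|\le e^{3\tau}$. For unbalanced $\delta$ the same
sum is at most $\Lambda m\tau$, and Lemma~\ref{lem:aux} applies. All other
factors in \eqref{eq:expand} are negligible. Thus
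$|F|\le\exp(4\tau-9\Lambda\eta m\tau)$ on the polydisc. Since
$4/\varrho\le e^{w_0}$, Cauchy's inequality shows that the coefficient
$\zeta$ of any monomial of weight less than $\eta m\tau$ satisfies
\begin{equation}\label{eq:upper}
 |\zeta|\le\exp(4\tau-7\Lambda\eta m\tau).
\end{equation}

\subsection{The arithmetic lower bound}

Suppose that some such coefficient is nonzero, and choose $\zeta\ne0$ of
least weight. In block $i$ of \eqref{eq:subst}, replace $U_a(t)$ by its
truncation after degree $\lfloor w_i/w_0\rfloor$. This changes $u_i$ by
terms of weight greater than $w_i$. The terms of least weight are therefore
unchanged, and so is $\zeta$.

After this replacement $\zeta$ is a rational number. The $v_{ij}$ are
integer vectors, so its denominator comes only from $a$ and from the
truncated series. It is at most
\[
 e^{\ell d_0}\prod_{i=1}^m\exp\Bigl(\frac{\ell w_i}{w_0}\,Gd_i\Bigr)
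 \le\exp(\tau+\eta m\tau).
\]
Since $\eta m\ge1$, this contradicts \eqref{eq:upper}. Hence, for every
$a\in\mathcal P_0$, the expansion of $F$ under \eqref{eq:subst} has no
monomial of weight less than $\eta m\tau$.

\subsection{Restriction to lines}

Restrict each $X_i$ to a general affine line $X_i=X_i^0+z_iX_i^1$ in
$\C^N$. The resulting polynomial in $(x,U_i,z_i)$ is nonzero, of weighted
degree at most $D=(G+2)m\tau$. The $i$th line meets the complexified
hyperplanes $\mathcal H(a,w_i)$ transversally, at pairwise distinct values
$z_i(a)$. On it, the variable $y_i$ of \eqref{eq:subst} is a constant
multiple of $z_i-z_i(a)$, and the $s_{ij}$ are affine functions of $z_i$.
So the restricted polynomial has order at least $\eta m\tau=3\theta D$ at
each center $(a,(0,z_i(a))_i)$. Theorem~\ref{thm:zero} gives
$|\mathcal P_0|\le\theta^{-M}$. This proves
Proposition~\ref{prop:cluster}.\qed

\section{Parameters and proof of the stated bound}\label{sec:end}

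Put $h=\log H>1$. We first divide $\mathcal P$ into $O(h)$ sets, each an
$\ell$-cluster with a common $\ell=O(h)$. The constants depend only on the
system.

By Liouville's inequality, the distance from $a\in\mathcal P$ to the
nearest zero of $T$ lies between $e^{-O(h)}$ and $e^{O(h)}$. Group the
points according to that zero and to the integer $j$ for which the distance
lies in $[2^j,2^{j+1})$. Each group lies in an interval of length
$2^{j+2}$. Divide this interval into $32$ equal parts. In a part that meets
the group, take one of its points as $x_1$, and put $\varrho=2^{j-1}$.
The conditions on the disc are immediate, and (A) gives the condition on
denominators.

Define $m$ by \eqref{eq:m} for this $\ell$, and put
$K=\lfloor\theta^{-M}\rfloor+1$. Since $M=O(1+\log h)$, we have
$K\le(2h)^{C'}$, where $C'$ depends only on the system and on $n,g,\eps$.

Suppose that, for an unbounded sequence of $Q$, more than $Z(2h)^C$ points
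are exceptional. Discard the at most $Z$ points at which $f_0$ vanishes,
and apply Lemma~\ref{lem:hyper} to the others.

For large $Q$, at most $Z$ points can have the same subspace $S$. Otherwise
a fixed set of $Z+1$ points would share a subspace $S_Q$ for an unbounded
sequence of $Q$. By Lemma~\ref{lem:hyper}(i), a limit of unit vectors of
$S_Q$ would give a nontrivial real combination of the $f_j$ vanishing at
all these points.

Take $C$ large enough in terms of $C'$, $n$ and the system. For each large
$Q$ in the sequence, the box principle then gives $K$ exceptional points in
one cluster, with the same $q$ and pairwise distinct subspaces $S$. Their
hyperplanes $\mathcal H$ are pairwise distinct. Since $\mathcal P$ is
finite, we may pass to a subsequence on which the $K$ points and $q$ are
fixed, and on which the numbers $b_J$ of Lemma~\ref{lem:hyper}(ii) converge
at each point. Let $b_J(a)$ be the limit increased by $\eps/(2r^2N)$. The
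hypotheses of Proposition~\ref{prop:cluster} now hold, so
$K\le\theta^{-M}$. This contradiction proves Theorem~\ref{thm:main}.\qed

The order of the choices is
\[
 (\text{system},n,g,\eps);\quad(\eta,G,\theta);\quad(H,\ell,w_0,m,K);\quad
 (f_j,\mathcal P_0);\quad w_1,\dots,w_m;\quad\tau .
\]
In particular $K$ is fixed before the functions, which is why $C$ does not
depend on their coefficients.

\section{Why the individual exponents remain open here}\label{sec:open}

The conjecture left open in \cite{C1} is that $\mu(\log\alpha)=2$ for every
positive algebraic $\alpha\ne1$. This paper does not prove it. Nor does it
prove $\mu(\log2/\log3)=2$ or $\mu(\log^22)=2$. Theorem~\ref{thm:main}
shows that few arguments can be exceptional at the same scale. It leaves
open the possibility that each argument is exceptional along its own sparse
sequence of scales.

To reach a single number by this route, one would have to carry its
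exceptional approximations to more than $Z(2\log H)^C$ arguments of height
at most $H$. The powers of $a$ supply only about $\log H$ of them.

\end{document}
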